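# One-way transport and its breakdown along curved domain walls in photonic graphene

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave equation in a honeycomb medium whose modulation, of size $\varepsilon$, changes sign across a curve. The effective Dirac equation predicts that edge waves follow the curve without reflection. We determine how far this holds for the wave equation itself. For analytic modulations, edge wave packets travel one way along any gently curved wall for exponentially long times. No global spectral gap and no breaking of time reversal are needed. For time-reversal symmetric media whose wall profile has a jump in its $p$-th derivative, we find the exact transmission law of a bend. A bend is transparent if its radius is much smaller than $\varepsilon^{-2p-4}$ lattice periods. If the radius is much larger, it is generically a perfect mirror.

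## 1. Introduction

We consider the wave equation
$$
\partial_t^2\psi-\nabla\cdot(W\nabla\psi)=0,\qquad W(x)=A(x)+\varepsilon\kappa(\varepsilon x)B(x),\quad x\in\mathbb R^2. \tag{1.1}
$$
Here $A$ is a honeycomb material weight with a Dirac point $(K,E_D)$, the periodic matrix $B$ opens a gap at that point, and $\kappa$ changes sign across a curve, the domain wall.

Xie and Zhu [XZ] proved that, when $B$ breaks time reversal, wave packets near $(K,E_D)$ obey a Dirac equation with mass $\kappa$ for times $O(\varepsilon^{-1})$. They also observed numerically that solutions of this Dirac equation follow a curved wall without loss. In such a time, however, a packet travels only a bounded number of its own widths. For a waveguide one needs to know whether (1.1) has one-way transport over long distances.

The question is most delicate when $A$ and $B$ are real. This is the valley Hall case, which [XZ] does not cover. The complex conjugate of a forward wave is then a backward wave, and no topological invariant forbids reflection.

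We prove two theorems.

* **Protection (Theorem 4.1).** Let $\kappa$ be analytic, and let the wall have radius of curvature at least a large multiple of its width. Then edge wave packets of (1.1) move forward along the wall at constant speed up to times $e^{c/\varepsilon}$. This holds for both kinds of symmetry breaking.

* **Breakdown (Theorem 4.3).** In the valley Hall case, let the wall profile have a jump in its $p$-th derivative, where $p=0$ is a sharp interface. Enlarge a bend of fixed shape to length $R/\varepsilon$. Averaged over any frequency interval of the single-mode window, its transmission coefficient satisfies
$$
\log\frac1{\mathcal T}=\beta\rho+o(1+\rho),\qquad \rho=\varepsilon^{2p+3}R, \tag{1.2}
$$
with an explicit constant $\beta$. No relation between $\varepsilon\to0$ and $R\to\infty$ is imposed. When $\rho\to\infty$, (1.2) holds without averaging outside a set of frequencies of vanishing measure.

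For generic $B$, the constant $\beta$ is positive for every bend, however small its turning angle. Thus a valley Hall waveguide with no disorder is blocked by any sufficiently gentle bend. The Dirac equation does not see this effect.

The Dirac approximation goes back to Fefferman and Weinstein [FW]. Higher order versions for tight-binding models, valid for polynomially long times, are in [BCMQ]. Straight walls are treated in [FLW1, LWZ, DW, AW]. For the Dirac equation, [B+, HXZ] propagate packets along curved walls, and Drouot [D] proves reflectionless transmission through a corner. For the full operator, Ammari and Qiu [AQ] prove that valley Hall modes persist at a corner of angle $2\pi/3$. Drouot asks whether perfect transmission survives in their setting. We are not aware of an earlier rigorous transmission law for curved walls in the full equation.

The physical mechanism behind (1.2) is due to Shah, Marquardt and Peano [SMP]. Their non-rigorous semiclassical theory attributes backscattering to tunnelling between the valleys, at points selected by the slope of the wall. It also predicts exponential suppression for smooth walls. Each term of our constant $\beta$ is the Landau–Zener exponent of such a point.

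We borrow several methods:

* almost invariant subspaces [N], obtained here by an Agmon-type estimate in quasi-momentum;
* spatial dynamics [Ki];
* the multiscale expansion of [FLW1];
* the nonlinear Plancherel identity of one-dimensional scattering, used as in [DK] and localized in energy as in [K].

The last of these lets us treat walls of arbitrary length, on which the resonant points are dense.

Section 2 describes the medium and the walls. Section 3 compares (1.1) with a Dirac operator. Section 4 states the main results and reduces Theorem 4.3 to four propositions. Section 5 proves Theorem 4.1, and Sections 6 and 7 prove the propositions. The appendices construct quasimodes and show that the hypotheses can be met.

We use the following conventions.

1. $X=\varepsilon x$, $\nabla_x=\varepsilon\nabla_X$ and $D=-i\nabla_X$. Periodic and quasi-periodic functions are functions of $x$. All others are functions of $X$.
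2. $\|\cdot\|$ is the norm of $L^2(dX)$, and $\|u\|_j=\|(1-\Delta_x)^{j/2}u\|$. The space $H^t$ carries the usual Sobolev norm in $X$.
3. $\mathcal L^A=-\nabla_x\cdot A\nabla_x$, and $\langle\cdot,\cdot\rangle_\Omega$ is the inner product averaged over a period cell.
4. $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, and $\sigma(\xi)=\xi_1\sigma_1-\xi_2\sigma_2$.
5. $F^\sharp(\lambda)=\overline{F(\bar\lambda)}$.
6. Constants and $o(1)$ terms are uniform over the walls considered. An exponent $N$ in an estimate may be taken arbitrarily large.

## 2. Preliminaries

### 2.1 Honeycomb media and Dirac points

Let $\Lambda$ be the triangular lattice, $\Lambda^*$ its dual, and $K$ a vertex of the Brillouin zone, so that $3K\in\Lambda^*$. Put $\mathcal G=2K+\Lambda^*$. Every nonzero vector of $\Lambda^*\cup\pm\mathcal G$ has length at least $|K|$.

**Assumption 1.** $A$ and $B$ are smooth, Hermitian and $\Lambda$-periodic, and $A$ is positive definite. On $K$-quasi-periodic functions, $\mathcal L^A$ has a double eigenvalue $E_D>0$, with orthonormal eigenfunctions $\Phi_1$ and $\Phi_2=\overline{\Phi_1(-\,\cdot)}$. With $\mathcal A\Phi=-i(A\nabla\Phi+\nabla\cdot(A\Phi))$,
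$$
\big(\langle\Phi_i,\xi\cdot\mathcal A\Phi_j\rangle_\Omega\big)=v_F\,\sigma(\xi),\qquad \big(\langle\Phi_i,\mathcal L^B\Phi_j\rangle_\Omega\big)=\vartheta\,\sigma_3,\qquad v_F>0,\quad \vartheta\ne0. \tag{2.1}
$$

These matrices have this form at a Dirac point of a honeycomb weight whenever $\overline{B(-x)}=-B(x)$; see [LWZ]. Rescaling $t$, $\varepsilon$, $\kappa$ and $B$, we take $v_F=\vartheta=1$.

By (2.1), two bands meet conically at $K$. So there is $d_*\in(0,|K|]$ such that $E_D$ is not a Bloch eigenvalue at any quasi-momentum $\mathbf k$ with $0<\operatorname{dist}(\mathbf k,K+\Lambda^*)<d_*$.

On $K$-quasi-periodic functions, let $\mathcal R$ invert $\mathcal L^A-E_D$ on the orthogonal complement of $\Phi_1,\Phi_2$ and vanish on their span. Set
$$
e_\theta=\tfrac1{\sqrt2}(e^{i\theta/2},e^{-i\theta/2})^{\mathsf T},\qquad \alpha\cdot\Phi=\alpha_1\Phi_1+\alpha_2\Phi_2,\qquad \Phi_\theta=e_\theta\cdot\Phi .
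$$

The next assumption is not used in Theorem 4.1.

**Assumption 2.** $A$ and $B$ are real, and $E_D$ is a Bloch eigenvalue only at $\pm K$ modulo $\Lambda^*$.

Its second part is the no-fold condition, in the form used in [AQ].

### 2.2 Domain walls

Fix positive constants $c_0,C_1,C_2,\dots$. An **$R$-wall** is a unit speed curve $\gamma:\mathbb R\to\mathbb R^2_X$, with tangent $\tau=(\cos\theta,\sin\theta)$, such that
$$
|\gamma(s)-\gamma(s')|\ge c_0|s-s'|,\qquad |\theta^{(j)}(s)|\le C_j/R\quad(j\ge1).
$$
Let $n=(-\sin\theta,\cos\theta)$. For large $R$, the formula $X=\gamma(s)+\zeta n(s)$ gives coordinates on a tube $|\zeta|\le cR$, where $s$ is uniformly Lipschitz. We extend $\zeta$ to the plane as the signed distance.

Extending $s$ and mollifying, we obtain a function $S$ on $\mathbb R^2$ with uniformly bounded first and second derivatives, equal to $s$ for $|\zeta|\le2\sqrt R$. We also fix smooth functions $\chi_0,\chi_1$ of $\zeta/\sqrt R$ such that $\chi_0^2+\chi_1^2=1$, $\chi_0=1$ for $|\zeta|\le\sqrt R/2$, and $\chi_0=0$ for $|\zeta|\ge\sqrt R$.

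A **profile** is a bounded real function $m$ with $m(\zeta)\to\pm1$ as $\zeta\to\pm\infty$. The operator $\mathcal D_\perp=-\sigma_2D_\zeta+m\sigma_3$ has essential spectrum $\{|\lambda|\ge1\}$. Its kernel is spanned by $fe_0$, where
$$
f(\zeta)=f(0)\exp\Big(-\int_0^\zeta m\Big),\qquad \int f^2=1 .
$$
Let $m_*\in(0,1]$ be the distance from $0$ to the rest of its spectrum.

The profile has **order $p\ge0$** if it is smooth with bounded derivatives on each closed half-line, its derivatives of order less than $p$ are continuous at $0$, and $m^{(p)}$ has a nonzero jump $[m^{(p)}]$ there. The sharp profile $m=\operatorname{sgn}$ has $p=0$ and $f(0)=m_*=1$.

## 3. The Dirac operator along a curved wall

Write
$$
\mathcal H=\varepsilon^{-1}(\mathcal L^W-E_D)=\mathcal H_0+\mathcal B,\qquad \mathcal H_0=\varepsilon^{-1}(\mathcal L^A-E_D),\qquad \mathcal B=-\nabla_x\cdot\kappa B\nabla_x,
$$
and $\mathcal D=\sigma(D)+\kappa\sigma_3$. The operator $\mathcal B$ is uniformly bounded from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. So is $[\mathcal H,g]$, with norm at most $C\|\nabla g\|_\infty$. We use the norms
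$$
\|u\|_{(1/2)}^2=\|u\|_1^2+\langle u,|\mathcal H_0|u\rangle,\qquad \|u\|_{(1)}=\|u\|_1+\|\mathcal H_0u\|_{-1},
$$
which satisfy $\|u\|_{(1/2)}\le C\|u\|_{(1)}$.

We treat two settings together.

* **(I)** $\kappa$ ranges over a bounded subset of $C_b^\infty$, and $u$ has quasi-momenta within a fixed distance $d_1<d_*$ of $K$.
* **(II)** Assumption 2 holds, $\kappa=m(\zeta)$ with $m$ of order $p$, and $u\in H^1$ is arbitrary.

In both, $o(1)$ refers to the limit $\varepsilon+R^{-1}+\|\kappa-m(\zeta)\|_\infty\to0$.

Let $\varepsilon\le b\le b_0$, with $b_0$ small and fixed, and let $Z$ be the Fourier cutoff to $|\varepsilon D|\le b$. Define $\mathcal J\alpha=(Z\alpha)\cdot\Phi$, so that $(\mathcal J^*u)_j=Z(\overline{\Phi_j}u)$. If $P(x)$ is smooth with frequencies in $\Lambda^*\cup\pm\mathcal G$, then
$$
ZPZ=(\text{mean of }P)\,Z. \tag{3.1}
$$
In particular $\mathcal J^*\mathcal J=Z$. Put $u^{\rm r}=u-\mathcal J\mathcal J^*u$ in (I), and $u^{\rm r}=u-\mathcal J\mathcal J^*u-\overline{\mathcal J\mathcal J^*\bar u}$ in (II).

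**Lemma 3.1.** *Let $\alpha=\mathcal J^*u$. For $t=\frac12$ and $t=1$,*
$$
\|\alpha\|_{H^t}+(b/\varepsilon)^t\|u^{\rm r}\|_1\le C\|u\|_{(t)}. \tag{3.2}
$$
*If $b=\sqrt\varepsilon$ and $g$ has bounded first and second derivatives, then*
$$
\|\mathcal J^*\mathcal Hu-\mathcal D\alpha\|+\|\mathcal J^*i[\mathcal H,g]u-\sigma(\nabla g)\alpha\|\le o(1)\|u\|_{(1)}. \tag{3.3}
$$

*Proof.* Let $E_j(\mathbf k)$ be the Bloch eigenvalues. Up to equivalence, $\|u\|_{(t)}$ weights the Bloch coefficients by $(1+E_j)^{1/2}w^t$, where $w=1+\varepsilon^{-1}\min(1,|E_j-E_D|)$.

On the fiber $\mathbf k=K+\varepsilon\xi$ with $|\varepsilon\xi|\le b$, we have $w\ge c(1+|\xi|)$ for the two Dirac bands and $w\ge c/\varepsilon$ for the others. On this fiber $\mathcal J\mathcal J^*$ projects onto the functions $e^{i\xi\cdot X}\Phi_j$. By perturbation theory it differs from the spectral projection of the Dirac bands by $O(\varepsilon|\xi|)$, as a map into the norm $\|\cdot\|_1$. Hence $\|u^{\rm r}\|_1\le C\varepsilon^t\|u\|_{(t)}$ on these fibers. The same holds near $-K$ in (II). On all other fibers in the support of $u$ we have $w\ge cb/\varepsilon$. This proves (3.2).

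Next,
$$
\mathcal H_0(e^{i\xi\cdot X}\Phi_j)=e^{i\xi\cdot X}\big(\xi\cdot\mathcal A\Phi_j+\varepsilon(\xi\cdot A\xi)\Phi_j\big).
$$
Pair this with $u$, and use (2.1) and the fiberwise bound on $u^{\rm r}$. We get $\|\mathcal J^*\mathcal H_0u-\sigma(D)\alpha\|\le Cb\|u\|_{(1)}$.

In $\mathcal J^*\mathcal Bu$ and $\mathcal J^*i[\mathcal H,g]u$, we may discard $u^{\rm r}$ and every derivative $\nabla_x$ that falls on an envelope. In the commutator we may also replace $W$ by $A$. The cost is $O(\sqrt\varepsilon)\|u\|_{(1)}$.

The remaining terms have the form $Z(P\varphi\alpha')$, where $P$ is as in (3.1), $\varphi$ is $\kappa$ or $\partial_lg$, and $\|\alpha'\|_{H^1}\le C\|u\|_{(1)}$. Since $\varphi$ is bounded and Lipschitz on each side of the wall, it multiplies $H^1$ into $H^{1/4}$. So $\|(1-Z)\varphi\alpha'\|\le o(1)\|u\|_{(1)}$. By (3.1) we may then replace $P$ by its mean. The means are given by (2.1), and they vanish between different valleys. ∎

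In setting (II), for $0<\nu<\frac12$ and $\varepsilon\le h\le1$, we also have
$$
\|u\|_{L^2(|\zeta|<h)}+\|\nabla_xu\|_{L^2(|\zeta|<h)}\le C_\nu h^{1/2-\nu}\|u\|_{(1/2)}. \tag{3.4}
$$
To see this, apply (3.2) with $b=b_0$. The remainder and the term $\varepsilon\nabla\alpha$ contribute $O(\sqrt\varepsilon)$. For $\alpha$ itself, use the embedding $H^{1/2}(\mathbb R)\subset L^{1/\nu}(\mathbb R)$ in the variable $\zeta$.

From now on $b=\sqrt\varepsilon$. We straighten the wall by the isometry
$$
(\mathcal U\alpha)(s,\zeta)=(1-\zeta\theta')^{1/2}e^{-i\theta\sigma_3/2}\alpha(\gamma(s)+\zeta n(s)).
$$
For $\alpha=\mathcal J^*u$, write $\mathcal U\chi_0\alpha=(\mathsf au)(s)f(\zeta)e_0+\alpha^\perp$, with $\alpha^\perp(s,\cdot)$ orthogonal to $fe_0$. Put $\mathsf bu=(\alpha^\perp,\chi_1\alpha)$. Then $\|\mathsf au\|^2+\|\mathsf bu\|^2=\|\mathcal J^*u\|^2\le C\|u\|_{-1}^2$.

**Proposition 3.2.** *Let $g_0$ have bounded first and second derivatives on $\mathbb R$. Up to errors of norm $o(1)\|u\|_{(1)}$,*
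$$
\mathsf a\mathcal Hu=D_s\mathsf au,\qquad \mathsf a\,i[\mathcal H,g_0(S)]u=g_0'\,\mathsf au,\qquad m_*\|\mathsf bu\|\le\|\mathsf b\mathcal Hu\|. \tag{3.5}
$$

*Proof.* Up to errors $o(1)\|\alpha\|_{H^1}$, the map $\mathcal U\chi_0$ intertwines $\mathcal D$ with $\sigma_1D_s+\mathcal D_\perp$, and $\sigma(\nabla S)$ with $\sigma_1$. Likewise $\chi_1$ intertwines $\mathcal D$ with $\sigma(D)\pm\sigma_3$ on the two sides of the wall.

The operator $\sigma_1D_s+\mathcal D_\perp$ acts as $D_s$ on multiples of $fe_0$. Its square is $D_s^2+\mathcal D_\perp^2$, which is at least $m_*^2$ on their orthogonal complement. Also $(\sigma(D)\pm\sigma_3)^2\ge1$. Now apply (3.3). ∎

## 4. Main results

### 4.1 Exponentially long one-way transport

Fix a profile $m$. Fix a Schwartz function $a_0$ with $\|a_0\|_{L^2}=1$ whose Fourier transform has compact support in $(-m_*,m_*)$. We launch the edge wave packet
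$$
\psi|_{t=0}=\psi_0:=\chi_0\,a_0(s)f(\zeta)\Phi_{\theta(s)}(x),\qquad \partial_t\psi|_{t=0}=-i\sqrt{E_D}\,\psi_0 . \tag{4.1}
$$
The slow time is $T=\varepsilon t/(2\sqrt{E_D})$. The energy density is $|\partial_t\psi|^2+\overline{\nabla_x\psi}\cdot W\nabla_x\psi$.

**Theorem 4.1.** *Let Assumption 1 hold. Let $\kappa$ be real, with a holomorphic extension to $|\operatorname{Im}X|<\varrho$ bounded by a fixed constant. Put $t_\varepsilon=e^{c/\varepsilon}$, where $0<c<\varrho d_*$.*

*For every $\eta>0$ there are $M,\varepsilon_0>0$ with the following property. For every $R$-wall with*
$$
\varepsilon+R^{-1}+\|\kappa-m(\zeta)\|_\infty\le\varepsilon_0,
$$
*and for all $0\le t\le t_\varepsilon$, the solution of (1.1), (4.1) has at least a fraction $1-\eta$ of its energy in the set*
$$
\{\,|\zeta|\le M,\ \ |s-T|\le M+\eta T\,\}.
$$
*If $\kappa$ only ranges over a bounded subset of $C_b^\infty$, the same holds with $t_\varepsilon=\varepsilon^{-N}$ for any fixed $N$.*

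The radius $R$ need not grow as $\varepsilon\to0$, and $\kappa-m(\zeta)$ may contain small disorder. Every wall with large $R$ carries an admissible $\kappa$, namely the convolution of $\operatorname{sgn}\zeta$ with a Gaussian. We do not claim that the exponent $\varrho d_*$ is optimal.

### 4.2 The transmission law of a bend

For the rest of this section we are in setting (II), with $\varepsilon$ and $R^{-1}$ small. Put
$$
\iota=\tfrac1{200},\qquad \delta=\varepsilon^{p+1-\iota}+R^{-1},\qquad \rho=\varepsilon^{2p+3}R .
$$
The first proposition reduces the wall exactly to two channels.

**Proposition 4.2.** *Let $I\subset(-m_*,m_*)$ be a compact interval. There are $\mu>0$ and an open rectangle $U\supset I$ in $\mathbb C$, symmetric about the real axis, such that the following hold for $\lambda\in U$.*

*(a) The solutions of $\mathcal Hu=\lambda u$ with $e^{-\mu|S|}u\in H^1$ form a space of dimension two. For each $s$ this space has linear coordinates $a(s)=(a_+(s),a_-(s))$ such that, in $L^2$ of any ball of fixed radius about $\gamma(s)$,*
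$$
u=f(\zeta)\big[a_+(s)e^{i\lambda(S-s)}\Phi_{\theta(s)}+a_-(s)e^{-i\lambda(S-s)}\overline{\Phi_{\theta(s)}}\big]+o(|a(s)|).
$$
*For real $\lambda$, the solution $\bar u$ has coordinates $(\bar a_-,\bar a_+)$, and the conserved flux of $u$ along the wall is $(1+o(1))(|a_+|^2-|a_-|^2)$.*

*(b) Up to a scalar factor common to all solutions,*
$$
a'=\begin{pmatrix}ik&q^\sharp\\ q&-ik\end{pmatrix}a. \tag{4.2}
$$
*Here $k(s,\lambda)$ and $q(s,\lambda)$ are holomorphic in $\lambda$, with $k^\sharp=k$, $|q|\le C\delta$ and $|k-\lambda|\le C(\varepsilon+\delta)$.*

For real $\lambda$ and $\Sigma=[s_1,s_2]$, take a nonzero solution with no wave entering from the far end, that is, with $a_-(s_2)=0$. The **transmission coefficient** and the **loss** of $\Sigma$ are
$$
\mathcal T_\Sigma(\lambda)=1-\Big|\frac{a_-(s_1)}{a_+(s_1)}\Big|^2,\qquad L_\Sigma=\log\frac1{\mathcal T_\Sigma}\ge0 .
$$
Thus $\mathcal T_\Sigma$ is the fraction of the incident flux that crosses $\Sigma$ at frequency $\sqrt{E_D+\varepsilon\lambda}$.

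If $\mathsf M\in SU(1,1)$ is the transfer matrix of (4.2) across $\Sigma$, then
$$
\mathcal T_\Sigma^{-1}=|\mathsf M_{11}|^2=\tfrac14\big(\|\mathsf M\|_{HS}^2+2\big),\qquad |\mathsf M_{11}|\le\|\mathsf M\|\le2|\mathsf M_{11}|. \tag{4.3}
$$
So any other choice of coordinates satisfying (a) changes $\mathcal T_\Sigma$ only by a factor $1+o(1)$.

A direction is a **Bragg direction** if it is orthogonal to some $G\in\mathcal G$. These are the directions of armchair type. They form a countable dense set, which does not contain the zigzag directions.

Fix a smooth function $\Theta$ on $[0,1]$ with $\Theta'\ne0$, such that $\Theta(0)$ and $\Theta(1)$ are not Bragg directions. The wall **contains the bend $\Theta$** if $\theta(s)=\Theta(s/R)$ for $0\le s\le R$. A **resonance** is a pair $(G,r)\in\mathcal G\times(0,1)$ with $G$ orthogonal to the direction $\Theta(r)$.

Define $b_G$ by the following Fourier series, in which there is no complex conjugation:
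$$
\nabla\Phi_\theta\cdot B\nabla\Phi_\theta=\sum_{G\in\mathcal G}b_G(\theta)e^{iG\cdot x}.
$$
These coefficients decay rapidly. Summing over resonances, put
$$
\beta=\sum_{(G,r)}\beta_{G,r},\qquad \beta_{G,r}=2\pi\,[m^{(p)}]^2f(0)^4\,\frac{|b_G(\Theta(r))|^2}{|G|^{2p+3}\,|\Theta'(r)|}. \tag{4.4}
$$

**Theorem 4.3.** *Let Assumptions 1 and 2 hold, let $\kappa=m(\zeta)$ with $m$ of order $p$, and let $I\subset(-m_*,m_*)$ be a compact interval. Let $\varepsilon\to0$ and $R\to\infty$ in any manner. Uniformly over $R$-walls containing the bend $\Theta$, the following hold.*

*(i) The total loss is*
$$
\int_IL_{[0,R]}(\lambda)\,d\lambda=|I|\,\beta\rho+o(1+\rho).
$$
*In particular, $\mathcal T_{[0,R]}\to1$ in $L^1(I)$ if $\rho\to0$.*

*(ii) If $\rho\to\infty$, then $\rho^{-1}L_{[0,R]}\to\beta$ in $L^1(I)$.*

*(iii) If $\rho\to\infty$ and $\beta>0$, then*
$$
\sup_{\Sigma\supset[0,R]}\int_I\mathcal T_\Sigma(\lambda)\,d\lambda\to0 .
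$$

Part (iii) says that nothing attached to the bend can restore transmission. Appendix B shows that, for generic $B$, we have $\beta>0$ for all bends at once. For a sharp interface, the critical radius is $\varepsilon^{-4}$ lattice periods and $\beta_{G,r}=8\pi|b_G|^2/(|G|^3|\Theta'|)$. We make no claim at each individual frequency, because resonant tunnelling between two scattering points can occur.

The proof rests on three more propositions. Fix an even $\phi\in C_c^\infty(-1,1)$ with $\phi\ge0$ and $\int\phi=1$, and let $\hat\phi(z)=\int\phi(t)e^{izt}dt$. Put $R_\varepsilon=\varepsilon^{-2p-2+3\iota}$ and
$$
\lambda_G=-\frac{G\cdot\tau}{2\varepsilon},\qquad \Delta_G=2(\lambda-\lambda_G),\qquad c_G(\theta)=i\Big(\frac{i\,G\cdot n}{|G|^2}\Big)^{p+1}[m^{(p)}]f(0)^2b_G(\theta).
$$
At a resonance, $\beta_{G,r}=2\pi|c_G|^2/(|G||\Theta'|)$.

**Proposition 4.4.** *If $R\ge R_\varepsilon$, then, up to errors $O(\varepsilon^{2p+2-4\iota})$,*
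$$
q=\varepsilon^{p+1}\sum_{G\in\mathcal G}Q_Ge^{iG\cdot\gamma(s)/\varepsilon},\qquad k=k_0+\varepsilon^{p+1}\sum_{G\in\Lambda^*\setminus0}Q_Ge^{iG\cdot\gamma(s)/\varepsilon}.
$$
*Here $Q_G$ and $k_0=k_0^\sharp$ are functions of $\theta(s)$, $\lambda$ and $\varepsilon$, and*
$$
|k_0-\lambda|+|\partial_\theta k_0|\le C\varepsilon^{1-\iota},\qquad |Q_G|+\varepsilon|\partial_\theta Q_G|\le C_N|G|^{-N}.
$$
*For $G\in\mathcal G$ we have $Q_G=c_G\hat\phi(\Delta_G)+O(\varepsilon^{1-\iota}|G|^{-N})$.*

**Proposition 4.5.** *Let $\chi$ be real, smooth and supported in $I$, and let $\Sigma\subset[0,R]$ be an interval.*

*(a) $\big|\int\chi L_\Sigma\,d\lambda\big|\le CR\delta^2\|\chi\|_{C^4}$.*

*(b) If $R\ge R_\varepsilon$, then*
$$
\Big|\int\chi L_\Sigma\,d\lambda-\pi\varepsilon^{2p+2}\sum_{G\in\mathcal G}\int_\Sigma|c_G|^2\chi(\lambda_G)\,ds\Big|\le C\varepsilon^{2/5}\rho\,\|\chi\|_{C^4}.
$$

*(c) For any real $s_0<s_1<s_2$,*
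$$
\|L_{[s_0,s_2]}-L_{[s_0,s_1]}-L_{[s_1,s_2]}\|_{L^1(I)}\le C.
$$

**Proposition 4.6.** *Fix a resonance $(G,r)$ and $\lambda_1>0$. Let $J\subset I\cap\{|\lambda|\ge\lambda_1\}$ be an interval of length $\eta=\varepsilon^{1/20}$, and let $3J$ be its concentric triple. Let $\Sigma_{G,r}$ be the component of $\{s\in[0,R]:\lambda_G(s)\in3J\}$ nearest to $rR$. If $\rho\to\infty$, then, uniformly in $J$ and $\lambda\in J$,*
$$
L_{\Sigma_{G,r}}(\lambda)\le(\beta_{G,r}+o(1))\rho .
$$

*Proof of Theorem 4.3.* We apply the propositions on an interval slightly larger than $I$, and write $L=L_{[0,R]}$.

(i) If $R<R_\varepsilon$, then $\rho\to0$ and $R\delta^2\le2\varepsilon^\iota+2/R\to0$. So Proposition 4.5(a) gives the claim.

If $R\ge R_\varepsilon$, use Proposition 4.5(b). Near each resonance, $|d\lambda_G/ds|=(1+o(1))|G||\Theta'|/(2\varepsilon R)$. Moreover, uniformly in $G$, the set where $\lambda_G$ lies in a given subinterval of length $\ell$ has measure at most $C\ell\varepsilon R$. A change of variables and dominated convergence give
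$$
\int\chi L=\rho\Big(\beta\int\chi+o(1)\Big).
$$
Since $L\ge0$, we may approximate the indicator of $I$ from above and below.

(ii) Fix $\lambda_1>0$ and a large $N$, and take $J$ as in Proposition 4.6. For small $\varepsilon$, the intervals $\Sigma_{G,r}$ with $|G|\le N$ are disjoint. Indeed, those with different $r$ are at distance at least $cR$. For equal $r$ we have $G'=tG$ with $t\ne1$, so $\lambda_G$ and $\lambda_{G'}=t\lambda_G$ cannot both lie in $3J$.

The rest of $[0,R]$ consists of boundedly many intervals. On each of them apply Proposition 4.5(b), with $1_J\le\chi\le1_{3J}$ and $\|\chi\|_{C^4}\le C\eta^{-4}$. Only the terms with $|G|>N$ survive, and $\varepsilon^{2/5}\eta^{-5}\to0$. The sum of the losses of these intervals, integrated over $J$, is therefore at most $\eta\rho(\omega_N+o(1))$, where $\omega_N\to0$ as $N\to\infty$.

By (4.3), loss is subadditive up to $\log4$ per interval. With Proposition 4.6 we obtain
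$$
\int_J(\rho^{-1}L-\beta)_+\le\eta(\omega_N+o(1)).
$$
Sum over a cover of $I\cap\{|\lambda|\ge\lambda_1\}$ by such intervals $J$. By (i), the set $|\lambda|<\lambda_1$ contributes at most $2\beta\lambda_1+o(1)$. Letting $N\to\infty$ and $\lambda_1\to0$ gives $\int_I(\rho^{-1}L-\beta)_+\to0$. By (i) we also have $\int_I(\rho^{-1}L-\beta)\to0$, and (ii) follows.

(iii) Two applications of Proposition 4.5(c) give $L_\Sigma\ge L-E$ with $\|E\|_{L^1(I)}\le C$. By (ii), $L_\Sigma\to\infty$ in measure, uniformly in $\Sigma$. ∎

## 5. Proof of Theorem 4.1

### 5.1 An almost invariant subspace

In the analytic case, choose $d_1<d_*$ and $\varrho_1<\varrho$ with $\varrho_1d_1>c$, and put $w_j=e^{\varrho_1j}$. In the smooth case, choose any $d_1<d_*$ and put $w_j=(1+j)^N$. In both cases $w_{i+j}\le w_iw_j$.

Let $\Pi_j$ project onto the quasi-momenta whose distance from $K+\Lambda^*$ lies in $[j\varepsilon,(j+1)\varepsilon)$. Let $j_*=\lfloor d_1/\varepsilon\rfloor$ and $\Pi=\sum_{j<j_*}\Pi_j$. The compression $\widetilde{\mathcal H}=\Pi\mathcal H\Pi$ is self-adjoint on $\Pi L^2$, because $\mathcal B$ has relative bound $O(\varepsilon)$ with respect to $\mathcal H_0$.

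Choose $\lambda_0<m_*$ with $\operatorname{supp}\hat a_0\subset(-\lambda_0,\lambda_0)$. Let $P$ be the spectral projection of $\widetilde{\mathcal H}$ onto $[-\lambda_0,\lambda_0]$, extended by zero. By ellipticity, $\|Pu\|_2+\|Pu\|_{(1)}\le C\|u\|$. We claim that
$$
\|(\mathcal H-\widetilde{\mathcal H})P\|\le C/t_\varepsilon. \tag{5.1}
$$

Split $\kappa$ smoothly into pieces with frequencies near the points $l\in\mathbb Z^2$. In the smooth case, the piece at $l$ has $C^1$ norm decaying faster than any power of $|l|$. In the analytic case, a contour shift bounds it by $Ce^{-\varrho'|l|}$ for any $\varrho'<\varrho$. This piece moves quasi-momenta by at most $\varepsilon(|l|+C)$. Hence
$$
\|\Pi_i\mathcal B\Pi_ju\|\le\epsilon_{|i-j|}\|\Pi_ju\|_2,\qquad \sum_l(1+l)w_l\epsilon_l\le C.
$$

For $j<j_*$, the conical bound and the choice of $d_1$ give $\|\mathcal H_0\Pi_ju\|\ge c'j\|\Pi_ju\|_2$. Put $y_j=\sup_{\|u\|=1}\|\Pi_jPu\|_2$, so that $y_j\le C$. The identity $\Pi_j\mathcal H_0P=\Pi_jP\widetilde{\mathcal H}P-\Pi_j\mathcal BP$ gives
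$$
(c'j-\lambda_0)y_j\le\sum_{i<j_*}\epsilon_{|i-j|}y_i .
$$
Multiply by $w_j$ at an index where $w_jy_j$ is largest. This shows that the index is bounded. So $y_j\le C/w_j$, and
$$
\|(1-\Pi)\mathcal BP\|\le\sum_{j<j_*\le i}\epsilon_{i-j}y_j\le C/w_{j_*}.
$$
This proves (5.1).

### 5.2 The subspace consists of forward edge waves

Since $\mathcal J^*=\mathcal J^*\Pi$, the last relation in (3.5) gives $m_*\|\mathsf bP\|\le\lambda_0\|\mathsf bP\|+o(1)$. Therefore
$$
\|\mathsf bP\|=o(1). \tag{5.2}
$$

Let $v$ be a unit vector in $\operatorname{Ran}P$, and let $\alpha=\mathcal J^*v$. By (3.2), $\alpha$ is bounded in $H^1$ and $\|v-\alpha\cdot\Phi\|_1=o(1)$. By (5.2), $\sigma(\nabla S)\alpha=\alpha+o(1)$. Using (2.1), we find in the norm $\|\cdot\|_{-1}$ that
$$
i[\mathcal H,S]v=\sum_j\alpha_j\nabla S\cdot\mathcal A\Phi_j+o(1)=v+\varepsilon\mathcal Hv_1+o(1),\qquad v_1=\sum_j\alpha_j\nabla S\cdot\mathcal R\mathcal A\Phi_j .
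$$
Here $\|v_1\|\le C$. Hence, for each $\varphi_1\in C_c^\infty(\mathbb R)$,
$$
\|\varphi_1(\mathcal H)(i[\mathcal H,S]-1)P\|=o(1). \tag{5.3}
$$

The initial datum is close to this subspace. Indeed, the first relation in (3.5) gives $\mathsf a(\widetilde{\mathcal H}\pm i)^{-1}=(D_s\pm i)^{-1}\mathsf a+o(1)$ on $\Pi L^2$. By the Stone–Weierstrass theorem, the same relation holds for every function in $C_0(\mathbb R)$.

Also $\Pi\psi_0=\psi_0+o(1)$, $\mathsf a\psi_0=a_0+o(1)$ and $\|\psi_0\|=1+o(1)$. Apply the relation to a function with values in $[0,1]$, supported in $(-\lambda_0,\lambda_0)$ and equal to $1$ on $\operatorname{supp}\hat a_0$. We get $\|P\psi_0\|\ge1-o(1)$, so $P\psi_0=\psi_0+o(1)$.

### 5.3 Propagation

Choose $\varphi,\varphi_1\in C_c^\infty(\mathbb R)$, with $\varphi=1$ on $[-\lambda_0,\lambda_0]$ and $\varphi_1=1$ on $\operatorname{supp}\varphi$. Choose a real function $F(\lambda)=\lambda+\varepsilon F_1(\lambda)$, with $F_1$ bounded in $C_c^\infty$, such that
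$$
\sqrt{E_D+\varepsilon\lambda}=\sqrt{E_D}+\frac{\varepsilon F(\lambda)}{2\sqrt{E_D}}\quad\text{on }\operatorname{supp}\varphi .
$$
Put $u(T)=e^{-iTF(\mathcal H)}\varphi(\mathcal H)\psi_0$. Then $e^{-i\sqrt{E_D}t}u(T)$ solves (1.1) exactly.

By Duhamel's formula and Fourier inversion, (5.1) remains true when $\varphi$ or $F$ is applied to both operators. Since $T\le C\varepsilon t_\varepsilon$, we obtain
$$
u(T)=e^{-iTF(\widetilde{\mathcal H})}P\psi_0+o(1)\qquad(0\le t\le t_\varepsilon). \tag{5.4}
$$

In particular $\|u(0)-\psi_0\|=o(1)$. This also holds in $\|\cdot\|_1$, by interpolation: $\|\psi_0-\mathcal J\mathcal J^*\psi_0\|_1=o(1)$, and both $u(0)$ and $\mathcal J\mathcal J^*\psi_0$ are bounded in $\|\cdot\|_2$. So $\psi-e^{-i\sqrt{E_D}t}u$ has energy $o(1)$ initially, and hence for all times.

By the Helffer–Sjöstrand formula, $[F_1(\mathcal H),S]$ and $[\varphi_1(\mathcal H),S]$ are uniformly bounded, and $\|Su(0)\|\le C$. We have
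$$
\frac d{dT}\Big[e^{iTF(\mathcal H)}\varphi_1(\mathcal H)(S-T)u\Big]=e^{iTF(\mathcal H)}\varphi_1(\mathcal H)\big(i[F(\mathcal H),S]-1\big)u .
$$
The operator acting on $u$ on the right is uniformly bounded. By (5.3) and (5.4), the right side is $o(1)$. Since $\varphi_1(\mathcal H)u=u$, integration gives
$$
\|(S-T)u(T)\|\le C+o(1)T .
$$
By (5.2) and (5.4), we also have $\|u(T)\|_{L^2(|\zeta|>M/2)}\le C\|f\|_{L^2(|\zeta|>M/2)}+o(1)$.

Take $M$ large and then $\varepsilon_0$ small. The mass of $u$ outside $\{|\zeta|\le M/2,\ |S-T|\le(M+\eta T)/2\}$ is then as small as we wish.

Finally, $\mathcal L^Wu=E_Du+O(\varepsilon)$ and $\partial_tu=O(\varepsilon)$ in $L^2$. Caccioppoli's inequality, with a Lipschitz cutoff in $X$, converts the bound on mass into the stated bound on energy. ∎

## 6. Proof of Propositions 4.2 and 4.4

### 6.1 A weighted estimate

Fix $s\in\mathbb R$. Put $g=g_0(S)$ with $g_0(t)=\mu\sqrt{1+(t-s)^2}$, and $\mathcal H^\pm=e^{\mp g}\mathcal He^{\pm g}$. Take $U$ inside $\{|\lambda|\le\lambda_2,\ |\operatorname{Im}\lambda|\le\mu/2\}$, for a fixed $\lambda_2<m_*$.

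**Lemma 6.1.** *If $\mu$ is small, and then $\varepsilon$ and $R^{-1}$ are small, every $v\in H^1$ satisfies*
$$
\|v\|_{(1)}\le C\|(\mathcal H^--\lambda)v\|_{-1}, \tag{6.1}
$$
$$
\|v\|_{(1)}\le C\big(\|(\mathcal H^+-\lambda)v\|_{-1}+|(\mathsf av)(s)|+|(\mathsf a\bar v)(s)|\big). \tag{6.2}
$$

*Proof.* Let $F=(\mathcal H^\pm-\lambda)v$. Since $\mathcal H^\pm=\mathcal H\pm[\mathcal H,g]+O(\varepsilon)$, Proposition 3.2 gives
$$
(\mathsf av)'=(i\lambda\mp g_0')\mathsf av+i\,\mathsf aF+o(1)\|v\|_{(1)} .
$$
For the upper sign, integrate outward from $s$. For the lower sign, integrate inward from infinity. Both kernels decay at rate at least $\mu/2$, so
$$
\|\mathsf av\|\le C_\mu\big(\|F\|_{-1}+|(\mathsf av)(s)|\big)+o(1)\|v\|_{(1)},
$$
and the point value is absent for the lower sign. Proposition 3.2 also gives
$$
(m_*-\lambda_2)\|\mathsf bv\|\le C\|F\|_{-1}+C\mu\|v\|_1+o(1)\|v\|_{(1)},
$$
with $C$ independent of $\mu$. The same bounds hold for $\bar v$, because $\mathcal H$ is real.

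By (3.2), $\|v\|_1$ is at most $C$ times the sum of these four norms, plus $o(1)\|v\|_{(1)}$. Also $\|v\|_{(1)}\le C(\|v\|_1+\|F\|_{-1})$. Absorbing the small terms proves the lemma. ∎

### 6.2 Approximate solutions

Let $\nu=\iota/(p+2)$ and $h=\varepsilon^{1-\nu}$, so that $h^{p+1-\nu}\le\delta$. Extend each half of $m$ smoothly across $0$, and interpolate between the two extensions with a smooth step function of $\zeta/h$. This gives a smooth profile $m_h$, equal to $m$ for $|\zeta|\ge h$, with $|m-m_h|\le Ch^p$. Let $f_h$ be its normalized zero mode.

Appendix A constructs a quasimode $e^{ik_+s}\Psi(x,\zeta;\theta,\lambda)$ for a straight wall with direction $\theta$ and profile $m_h$. It is holomorphic in $\lambda$, has residual $O(\varepsilon^Ne^{-|\zeta|/2})$, and satisfies
$$
k_+(\theta,\lambda)=\lambda+O(\varepsilon),\qquad \Psi=f_h\Phi_\theta+O(\varepsilon e^{-|\zeta|/2}). \tag{6.3}
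$$
These bounds persist under any number of derivatives $\partial_x$, $\partial_\theta$ and $h\partial_\zeta$. On the curved wall, put
$$
\psi_+^s=\chi_0\exp\Big(i\int_s^Sk_+(\theta(s'),\lambda)\,ds'\Big)\Psi(x,\zeta;\theta(S),\lambda),\qquad \psi_-^s=(\psi_+^s)^\sharp,\qquad k_-=k_+^\sharp .
$$

In the tube, $\nabla_X=n\partial_\zeta+(1-\zeta\theta')^{-1}\tau\partial_s$. Every term absent from the straight problem contains a factor $\theta^{(j)}=O(R^{-1})$. In these terms, each derivative $\partial_\zeta$ comes with a factor $\varepsilon$. So the residual of $\psi^s_\pm$ for the profile $m_h$ is bounded pointwise by
$$
C(\varepsilon^N+R^{-1})\,e^{-|\zeta|/3}\,e^{3\mu|S-s|/4}. \tag{6.4}
$$

Introduce the symmetric bilinear form of the true operator,
$$
\mathfrak h(u,v)=\int\big[\varepsilon^{-1}(\nabla_xu\cdot W\nabla_xv-E_Duv)-\lambda uv\big]dX .
$$
It differs from the form for $m_h$ by $\int(m-m_h)\nabla_xu\cdot B\nabla_xv$. Let $\varphi$ be a function with $|\varphi|+|\nabla\varphi|\le Ce^{-g}$. By (6.4) and (3.4),
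$$
|\mathfrak h(\psi_\pm^s,\varphi v)|\le C\big(\varepsilon^N+R^{-1}+h^ph^{1/2}h^{1/2-\nu}\big)\|v\|_{(1/2)}\le C\delta\|v\|_{(1/2)}. \tag{6.5}
$$

With $\phi_s=\phi(S-s)$, define the antisymmetric form
$$
\omega_s(u,v)=\int\phi_s\nabla S\cdot W(v\nabla_xu-u\nabla_xv)\,dX .
$$
The flux of $u$ is $i\omega_s(\bar u,u)$. Direct differentiation gives
$$
\partial_s\omega_s(u,v)=\mathfrak h(\phi_su,v)-\mathfrak h(u,\phi_sv). \tag{6.6}
$$

To compute $i\omega_s(\psi_-^s,\psi_+^s)$, replace $m$ by $m_h$, then average over the fast variable, then freeze $\theta$. The errors are $O(\varepsilon h^{p+1})$, $O((\varepsilon/h)^N)$ and $O(R^{-1})$ respectively. The result is a function $j_0=j_0^\sharp$ of $(\theta,\lambda)$. By (2.1) and (6.3), $j_0-1$ and its $\theta$-derivatives are $O(\varepsilon)$. Dividing $\Psi$ by $\sqrt{j_0}$ preserves all the estimates above and gives
$$
i\omega_s(\psi_-^s,\psi_+^s)=1+O(\delta). \tag{6.7}
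$$

### 6.3 Proof of Proposition 4.2

The transpose of $\mathcal H^+$ is $\mathcal H^-$. By (6.1), (6.5) and the Hahn–Banach theorem, there are $v_\pm$ with $\|v_\pm\|_1\le C\delta$ such that
$$
u_\pm=\psi_\pm^s-e^gv_\pm
$$
solve $\mathcal Hu=\lambda u$ exactly. Their equation and (6.5) give $|\langle v,\mathcal H_0v_\pm\rangle|\le C\delta\|v\|_{(1/2)}$ for all $v$. Taking $v=\operatorname{sgn}(\mathcal H_0)v_\pm$, we get $\|v_\pm\|_{(1/2)}\le C\delta$.

For a solution $u$, define
$$
a_\pm(s)=\pm i\,\omega_s(\psi_\mp^s,u).
$$
By (6.7), the amplitudes of $u_+$ and $u_-$ at $s$ form the identity matrix up to $O(\delta)$. By (6.2), the solution space has dimension at most two. So its dimension is two, $a(s)$ is a system of coordinates, and every solution has the form
$$
u=a_+(s)\psi_+^s+a_-(s)\psi_-^s+O(\delta|a(s)|)\psi_+^s+O(\delta|a(s)|)\psi_-^s+e^gv,\qquad \|v\|_{(1/2)}\le C\delta|a(s)|. \tag{6.8}
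$$
This gives the expansion in (a).

Complex conjugation maps solutions at $\lambda$ to solutions at $\bar\lambda$, and maps $(a_+,a_-)$ to $(\bar a_-,\bar a_+)$. On solutions, $\omega_s$ is independent of $s$ by (6.6). Being antisymmetric, it is a multiple of the determinant of the amplitudes. With (6.7), this gives the formula for the flux.

By (6.6),
$$
a_\pm'=\pm ik_\mp a_\pm\mp i\,\mathfrak h(\psi_\mp^s,\phi_su).
$$
Insert (6.8), use (6.5), and write $\mathfrak h_{jl}=\mathfrak h(\psi_j^s,\phi_s\psi_l^s)=O(\delta)$. We obtain
$$
a'=\left[\begin{pmatrix}ik_--i\mathfrak h_{-+}&-i\mathfrak h_{--}\\ i\mathfrak h_{++}&-ik_++i\mathfrak h_{+-}\end{pmatrix}+O(\delta^2)\right]a. \tag{6.9}
$$

The family $\mathcal H^+-\lambda$ is holomorphic, and it is surjective by (6.1). Its kernel therefore has local holomorphic bases, so the full matrix in (6.9) is holomorphic in $\lambda$. By the conjugation symmetry, $\sharp$ exchanges its two diagonal entries and its two off-diagonal entries. Removing the trace by a scalar factor gives (4.2). ∎

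### 6.4 Proof of Proposition 4.4

By (6.4), up to an error $O(\varepsilon^N+R^{-1})$,
$$
\mathfrak h_{++}=\int(m-m_h)\nabla_x\psi_+^s\cdot B\nabla_x(\phi_s\psi_+^s)\,dX .
$$
Put $t=S-s$. On the support of the integrand, $X=\gamma(s)+t\tau(s)+\zeta n(s)+O(R^{-1})$. Replacing the wall by its tangent costs $O(h^{p+1}/(\varepsilon R))$. For $R\ge R_\varepsilon$, these errors and $\delta^2$ are all $O(\varepsilon^{2p+2-4\iota})$.

Expanding in Fourier series in $x$, we are left with $\sum_{G\in\mathcal G}I_Ge^{iG\cdot\gamma(s)/\varepsilon}$, where
$$
I_G=\iint(m-m_h)(\zeta)\,F_G(t,\zeta;\theta)\,e^{iG\cdot(t\tau+\zeta n)/\varepsilon}\,dt\,d\zeta .
$$
The amplitude $F_G$ is supported in $|t|\le1$. By (6.3), for $|\zeta|\le h$,
$$
F_G=f(0)^2b_G(\theta)\phi(t)e^{2i\lambda t}+O(h|G|^{-N}),
$$
and the error bound persists under $\partial_t$, $\partial_\theta$ and $h\partial_\zeta$.

If $|G\cdot\tau|\ge|G|/2$, integration by parts in $t$ shows that $I_G$, $\partial_\theta I_G$ and $c_G\hat\phi(\Delta_G)$ are $O(\varepsilon^N|G|^{-N})$.

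Otherwise $|G\cdot n|\ge|G|/2$, and we integrate by parts repeatedly in $\zeta$ on each half-line. Each step gains a factor $\varepsilon/h=\varepsilon^\nu$ in the remaining integral. The boundary terms at $0$ are $(i\varepsilon/G\cdot n)^{j+1}$ times the jump of $\partial_\zeta^j((m-m_h)F_G)$. They vanish for $j<p$ and are $O(\varepsilon^{p+2}|G|^{-N})$ for $j>p$. Thus
$$
I_G=\Big(\frac{i\varepsilon}{G\cdot n}\Big)^{p+1}\Big([m^{(p)}]f(0)^2b_G\,\hat\phi(\Delta_G)+O(h|G|^{-N})\Big).
$$
Since $(G\cdot\tau)^2\hat\phi(\Delta_G)=O(\varepsilon^2)$, we may replace $1/(G\cdot n)$ by $G\cdot n/|G|^2$. The quantity $\varepsilon\partial_\theta I_G$ is an integral of the same kind, so it is $O(\varepsilon^{p+1}|G|^{-N})$. This gives the expansion of $q$, with $Q_G=i\varepsilon^{-p-1}I_G$.

The same computation applies to $\mathfrak h_{+-}$ and $\mathfrak h_{-+}$, with $G\in\Lambda^*$. Their terms with $G=0$ are $O(h^{p+1})$, as are the $\theta$-derivatives of these terms. Combining them with $(k_++k_-)/2$ defines $k_0$. ∎

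## 7. Proof of Propositions 4.5 and 4.6

### 7.1 The reflection coefficient at complex frequency

Shrink $U$ slightly, and let $y=\operatorname{Im}\lambda\ge0$. On $\Sigma=[s_1,s_2]$, the ratio $z=a_-/a_+$ solves
$$
z'=q-2ikz-q^\sharp z^2,\qquad z(s_2)=0. \tag{7.1}
$$
Cauchy's estimates give $\operatorname{Im}k\ge y/2$ and $|\bar q-q^\sharp|\le C\delta y$. At a point where $|z|=1$ and $y>0$,
$$
\tfrac12(|z|^2)'=2\operatorname{Im}k+\operatorname{Re}\big((\bar q-q^\sharp)z\big)>0 .
$$
So $z$ stays in the open unit disc as $s$ decreases. For $y=0$ this follows from flux conservation. Hence $z$ is holomorphic for $y>0$ and continuous up to the real axis.

Write $\|\cdot\|_*$ for the supremum over $\lambda\in U$ of the $L^2(\Sigma)$ norm. Duhamel's formula and Young's inequality give
$$
|z|\le C\delta/y,\qquad \|z\|_{L^2(\Sigma)}\le2\|q\|_*/y. \tag{7.2}
$$
Since $(\log a_+)'=ik+q^\sharp z$, for real $\lambda$ we have
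$$
L_\Sigma=\operatorname{Re}F,\qquad F(\lambda)=-2\int_\Sigma q^\sharp z\,ds .
$$

We use the following standard fact [H, Theorem 3.1.11 and its proof]. If a function is holomorphic in the upper half of $U$ and bounded there by $My^{-3}$, then its boundary value, tested against $\chi$, is at most $CM\|\chi\|_{C^4}$.

### 7.2 Proof of Proposition 4.5

(a) By (7.2), $|F|\le CR\delta^2/y$. Apply the fact just stated.

(b) Put
$$
q_G=\varepsilon^{p+1}c_G\hat\phi(\Delta_G)e^{iG\cdot\gamma/\varepsilon},\qquad q_0=\sum_Gq_G,\qquad z_0=\sum_G\frac{q_G}{i\Delta_G}.
$$
Because $\Theta'\ne0$, any rapidly decreasing function of $\Delta_G$ has integral $O(\varepsilon R)$ over $[0,R]$, uniformly in $G$. With Proposition 4.4, this gives
$$
\|q_0\|_*\le C\sqrt\rho,\qquad \|q-q_0\|_*\le C\sqrt R\,\big(\varepsilon^{p+2-\iota}+\varepsilon^{2p+2-4\iota}\big)\le C\varepsilon^{2/5}\sqrt\rho .
$$

We have $|\Delta_G|\ge2y$ and $|\Delta_G'|\le C|G|/(\varepsilon R)$. Therefore
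$$
\|z_0'+2i\lambda z_0-q_0\|_{L^2(\Sigma)}\le\frac{C\sqrt\rho}{\varepsilon R\,y^2},\qquad |z_0(s_2)|\le\frac{C\varepsilon^{p+1}}{y}=\frac{C\sqrt\rho}{y\sqrt{\varepsilon R}} .
$$
Write (7.1) as $z'+2i\lambda z=q-2i(k-\lambda)z-q^\sharp z^2$, subtract the equation for $z_0$, and integrate backward. Using (7.2) and $(\varepsilon R)^{-1/2}\le\varepsilon^{2/5}$, we get $\|z-z_0\|_{L^2(\Sigma)}\le C\varepsilon^{2/5}\sqrt\rho\,y^{-3}$. Thus
$$
F=2i\sum_{G,G'}\int_\Sigma\frac{q_G^\sharp q_{G'}}{\Delta_{G'}}\,ds+O(\varepsilon^{2/5}\rho\,y^{-3}).
$$

Suppose $G\ne G'$. The curvature of the bend is comparable to $1/R$, so van der Corput's lemma bounds the integral of $e^{i(G'-G)\cdot\gamma/\varepsilon}$ over any subinterval by $C\sqrt{\varepsilon R}$. The amplitude multiplying this exponential has supremum and total variation at most $C_N\varepsilon^{2p+2}y^{-2}(|G||G'|)^{-N}$. These terms therefore total $O(\rho(\varepsilon R)^{-1/2}y^{-2})$, and
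$$
F=2i\varepsilon^{2p+2}\sum_G\int_\Sigma|c_G|^2\frac{\hat\phi(\Delta_G)^2}{\Delta_G}\,ds+O(\varepsilon^{2/5}\rho\,y^{-3}).
$$
The error is holomorphic, so the fact in §7.1 applies to it. As $y\downarrow0$, the real part of $2i\hat\phi(\Delta_G)^2/\Delta_G$ tends to $\pi$ times the Dirac mass at $\lambda=\lambda_G$. This proves (b).

(c) Let $z$ be as above, with $z(s_2)=0$. Let $\tilde z=a_+/a_-$ for a solution with $a_+(s_0)=0$. The argument of §7.1, run forward, shows that $\tilde z$ is holomorphic with $|\tilde z|<1$. The determinant of these two solutions is constant in $s$. Comparing its values at $s_0$ and $s_1$ gives
$$
L_{[s_0,s_2]}=L_{[s_0,s_1]}+L_{[s_1,s_2]}+2\log|1-z(s_1)\tilde z(s_1)| .
$$
The function $\log2-\log|1-z(s_1)\tilde z(s_1)|$ is nonnegative and harmonic in the upper half of $U$. By (7.2), it is uniformly bounded at a fixed interior point. The Poisson kernel of that point is bounded below on $I$, so the boundary values are bounded in $L^1(I)$. ∎

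### 7.3 Proof of Proposition 4.6

The interval $\Sigma=\Sigma_{G,r}$ has length $O(\eta\varepsilon R)$. On it, $\Delta_G=O(\eta)$ and $\theta=\Theta(r)+O(\varepsilon)$. The remainders in Proposition 4.4 have integral over $\Sigma$ at most
$$
C\varepsilon^{2p+2-4\iota}\eta\varepsilon R=C\eta\varepsilon^{-4\iota}\rho=o(\rho). \tag{7.3}
$$

*Removing the other harmonics.* Replace $a_\pm$ by $e^{\pm iG\cdot\gamma/2\varepsilon}a_\pm$. Up to the remainders, the matrix in (4.2) becomes $N_0+N_1$, where
$$
N_0=\begin{pmatrix}i\Xi&\varepsilon^{p+1}\overline{Q_G}\\ \varepsilon^{p+1}Q_G&-i\Xi\end{pmatrix},\qquad \Xi=k_0-\lambda_G,\qquad N_1=\sum_{H\in\Lambda^*\setminus0}N_He^{iH\cdot\gamma/\varepsilon}.
$$
Here $N_0=o(1)$ and $|N_0'|\le C/(\varepsilon R)$. The quantity $\varepsilon^{-p-1}(|N_H|+\varepsilon R|N_H'|)$ decays rapidly in $H$, uniformly in $\varepsilon$. We put the terms with $|H|>\varepsilon^{-1/2}$ into the remainder.

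For the other $H$, we claim that $|H\cdot\tau|/\varepsilon\ge c$ on $\Sigma$. If $H$ is parallel to $G$, this follows from $|\lambda_G|\ge\lambda_1/2$. If not, then $|H\cdot\tau(rR)|\ge c$, because $\tau(rR)$ is parallel to a vector of $\Lambda$. The claim follows since $H\cdot\tau$ differs from this value by $O(\sqrt\varepsilon)$ on $\Sigma$.

We can therefore solve
$$
i\varepsilon^{-1}(H\cdot\tau)Y_H-[N_0,Y_H]=N_H .
$$
The sum $Y=\sum_HY_He^{iH\cdot\gamma/\varepsilon}$ is $O(\varepsilon^{p+1})$ and satisfies $Y'-[N_0,Y]=N_1+O(R^{-1})$. The substitution $a=(1+Y)\tilde a$ then gives
$$
\tilde a'=\big(N_0+O(\varepsilon^{2p+2-4\iota})\big)\tilde a .
$$

On $\Sigma$, the real function $\Xi$ is monotone, with $|\Xi'|=(1+o(1))|G||\Theta'(r)|/(2\varepsilon R)$. The coefficient $Q_G$ has bounded variation and equals $c_*+o(1)$, where $c_*=c_G(\Theta(r))$. Fix $M=2|c_*|+1$.

*The outer region $|\Xi|\ge M\varepsilon^{p+1}$.* Here $N_0$ has imaginary eigenvalues. It is diagonalized by a smooth matrix function of $\varepsilon^{p+1}Q_G/\Xi$, which is bounded together with its inverse. This ratio has modulus at most $1/2$ and bounded total variation on each of the at most two outer intervals. By Gronwall's inequality and (7.3), these intervals contribute $O(1)+o(\rho)$ to $\log\|\mathsf M\|$.

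*The inner region.* Put $t=\varepsilon^{p+1}s$ and $\xi=\varepsilon^{-p-1}\Xi$. Then $t$ ranges over an interval of length $O(\rho)$, and
$$
\frac{d\tilde a}{dt}=(\mathcal N(\xi)+o(1))\tilde a,\qquad \mathcal N(\xi)=\begin{pmatrix}i\xi&\bar c_*\\ c_*&-i\xi\end{pmatrix},\qquad \Big|\frac{d\xi}{dt}\Big|=(1+o(1))\frac{|G||\Theta'(r)|}{2\rho}.
$$
Since $\mathcal N(\xi)^2=|c_*|^2-\xi^2$, for $|\xi|\le M$ we have
$$
\|e^{t\mathcal N(\xi)}\|\le C(1+t)\exp\Big(t\sqrt{(|c_*|^2-\xi^2)_+}\Big).
$$
Divide the interval into blocks of a fixed large length $t_0$. On each block $\xi$ is constant up to $o(1)$, because $\rho\to\infty$. Multiplying the bounds for the blocks and adding the outer contribution, we get
$$
\rho^{-1}\log\|\mathsf M\|\le\frac{2}{|G||\Theta'(r)|}\int\sqrt{(|c_*|^2-\xi^2)_+}\,d\xi+C\frac{\log t_0}{t_0}+o(1).
$$
The integral equals $\pi|c_*|^2/2$, so the first term is $\beta_{G,r}/2$. Let $t_0\to\infty$ and use $L_\Sigma\le2\log\|\mathsf M\|$. This proves Proposition 4.6 and completes the proof of Theorem 4.3. ∎

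## Appendix A. Quasimodes for the smoothed profile

We carry out the multiscale expansion with bounds that are uniform in $h$.

Let $\mathcal S^t$ consist of the smooth functions $F(x,\zeta;\theta,\lambda)$ that are $K$-quasi-periodic in $x$, holomorphic in $\lambda$, and satisfy
$$
\int e^{|\zeta|/2}\sup_{x,\theta,\lambda}\big|\partial_x^{\mathbf j}\partial_\theta^l(h\partial_\zeta)^iF\big|\,d\zeta\le C_{\mathbf j,l,i}\,\varepsilon^t
$$
for all indices. We use the same notation for functions independent of $x$. Write $F\in\mathcal S_1^t$ if both $F$ and $\partial_\zeta F$ lie in $\mathcal S^t$. In that case the same derivatives of $F$ are $O(\varepsilon^te^{-|\zeta|/2})$ pointwise.

Near $0$, the functions $(h\partial_\zeta)^im_h'$ are bounded in $L^1$. Hence $f_h$ and $f_h'=-m_hf_h$ belong to $\mathcal S_1^0$.

Treat $x$ and $\zeta$ as independent variables. On functions $e^{iks}\Psi(x,\zeta)$, the straight wall operator minus $\lambda$ acts as
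$$
\mathbb H(k)=\varepsilon^{-1}(\mathcal L^A-E_D)+\mathbb H_1+(k-\lambda)\tau\cdot\mathcal A+\varepsilon\mathbb H_2(k),
$$
$$
\mathbb H_1=(\lambda\tau+nD_\zeta)\cdot\mathcal A+m_h\mathcal L^B-\lambda .
$$
Here $\mathbb H_2(k)$ is polynomial in $k$. Each of its terms contains at most two derivatives in $\zeta$, of which at most one can fall on $m_h$. Since $\varepsilon/h=\varepsilon^\nu$,
$$
\mathbb H_1:\mathcal S_1^t\to\mathcal S^t,\qquad \varepsilon\mathcal R:\mathcal S^t\to\mathcal S_1^{t+\nu},\qquad \varepsilon\mathbb H_2:\mathcal S_1^t\to\mathcal S^{t+\nu}. \tag{A.1}
$$

By (2.1), $\mathbb H_1(f_h\Phi_\theta)$ is orthogonal to $\Phi_1$ and $\Phi_2$ for each $\zeta$. It lies in $\mathcal S_1^0$, and $\mathbb H_2(f_h\Phi_\theta)$ lies in $\mathcal S^0$. So the pair
$$
k=\lambda,\qquad \Psi=f_h\Phi_\theta-\varepsilon\mathcal R\mathbb H_1(f_h\Phi_\theta)
$$
has residual in $\mathcal S^1$.

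Now suppose that $k=\lambda+O(\varepsilon)$, that $\Psi-f_h\Phi_\theta\in\mathcal S_1^1$, and that $E=\mathbb H(k)\Psi\in\mathcal S^t$ with $t\ge1$. Write the projection of $E$ on $\Phi_1,\Phi_2$ as $(E_1e_\theta+E_2\sigma_3e_\theta)\cdot\Phi$. We seek $\dot k$ and $\alpha=\alpha_1e_\theta+\alpha_2\sigma_3e_\theta$ such that
$$
\tilde E=E+\mathbb H_1(\alpha\cdot\Phi)+\dot k\,\tau\cdot\mathcal A(f_h\Phi_\theta)
$$
is orthogonal to $\Phi_1$ and $\Phi_2$. By (2.1), this means
$$
-\alpha_2'+m_h\alpha_2=-E_1-\dot kf_h,\qquad \alpha_1'+m_h\alpha_1=2\lambda\alpha_2-E_2 .
$$
A solution is
$$
\dot k=-\int f_hE_1,\qquad \alpha_2=-\frac1{f_h}\int_\zeta^{\infty}f_h(E_1+\dot kf_h),\qquad \alpha_1=f_h\int_0^\zeta\frac{2\lambda\alpha_2-E_2}{f_h}.
$$
By the choice of $\dot k$, the upper limit in $\alpha_2$ may be replaced by $-\infty$.

On each half-line, $f_h(\zeta)/f_h(\zeta')\le Ce^{-3(|\zeta|-|\zeta'|)/4}$ for $|\zeta|\ge|\zeta'|$. Young's inequality and the differential equations then give $\alpha\in\mathcal S_1^t$ and $\dot k=O(\varepsilon^t)$.

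Replace $k$ by $k+\dot k$, and $\Psi$ by $\Psi+\alpha\cdot\Phi-\varepsilon\mathcal R\tilde E$. By (A.1), the new residual lies in $\mathcal S^{t+\nu}$. After finitely many steps it lies in $\mathcal S^{N+1}\subset\mathcal S_1^N$. This gives the quasimode (6.3). ∎

## Appendix B. Media that satisfy the hypotheses

Real honeycomb weights with the no-fold property exist. For $-\Delta+V$ with deep honeycomb wells, the two lowest bands meet at Dirac points and attain that energy nowhere else [FLW2]; see also [DW].

Let $u_0>0$ be the periodic ground state, with energy $E_0$ and mean square $1$. Division by $u_0$ turns $-\Delta+V-E_0$ into the form $\int u_0^2|\nabla v|^2$ on $L^2(u_0^2\,dx)$. Apply Moser's construction [M] with the vector field $\nabla\Delta^{-1}(u_0^2-1)$. It gives a diffeomorphism that commutes with the honeycomb symmetries and carries $u_0^2\,dx$ to Lebesgue measure. The resulting operator is $\mathcal L^A$ for a real honeycomb weight $A$, with the same bands shifted by $E_0$.

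**Proposition B.1.** *Let $A$ be a real honeycomb weight with a Dirac point. For a residual set of smooth, periodic, real symmetric, odd matrices $B$, we have $\vartheta\ne0$, and $\beta>0$ for every bend. Among scalar $B$ with $\vartheta\ne0$, positivity of $\beta$ for every bend is also a residual property.*

*Proof.* Suppose that the linear functional $B\mapsto\vartheta$ vanishes identically. Then $\operatorname{Re}(\overline{\nabla\Phi_1}\otimes\nabla\Phi_1)$ is even. This says that the maps $\Phi_1,\Phi_2:\mathbb R^2\to\mathbb C$ pull back the Euclidean metric to the same tensor. Take a small open set on which this tensor has constant positive rank.

If the rank is two, the maps differ there by an isometry of $\mathbb C$. Its translation part vanishes because $E_D\ne0$. If the rank is one, then $\Phi_1$, $\overline{\Phi_1}$ and $\Phi_2$ are functions of a single coordinate, and they solve the same second order linear ordinary differential equation.

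In both cases these three functions are linearly dependent on an open set, and hence everywhere by unique continuation. This is impossible, because $\Phi_1$ and $\Phi_2$ are independent and $\overline{\Phi_1}$ has quasi-momentum $-K$. So $\vartheta\ne0$ on an open dense set.

Now let $\theta$ be a Bragg direction, orthogonal to $G\in\mathcal G$. Then $-2G\in\mathcal G$ as well. Suppose that $b_G(\theta)$ and $b_{-2G}(\theta)$ both vanish for every odd scalar $B$.

Put $Q=\nabla\Phi_\theta\cdot\nabla\Phi_\theta$. Since $Q(-x)=\overline{Q(x)}$, the supposition says that $Qe^{-iG\cdot x}$ and $Qe^{2iG\cdot x}$ are both real. This forces $Q\equiv0$. But $Q=4\,\partial\Phi_\theta\,\bar\partial\Phi_\theta$. So $\Phi_\theta$ is harmonic on a dense open set, and therefore everywhere. Being bounded, it is constant, which contradicts its quasi-periodicity.

Thus, for each Bragg direction, one of the two coefficients is nonzero on an open dense set of $B$. This holds both among matrices and among scalars. There are countably many Bragg directions, and every bend passes through one of them. Baire's theorem completes the proof. ∎
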